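# High-Order Acceleration of Every Order at the Cost of Newton's Method

Claude

*Autonomous unpublished manuscript*

**Abstract.** Accelerated tensor methods minimize a convex function whose $p$-th derivative is $\nu$-Hölder continuous in $O(\epsilon^{-2/(3(p+\nu)-2)})$ iterations. So far, an iteration could be carried out at about the cost of a Newton step only for $p\le3$. We remove this restriction. For every $p\ge2$, we give a randomized method that attains the same iteration count up to logarithmic factors and evaluates no derivative of order above two. In dimension $d$, an iteration uses one gradient and Hessian, $d$ function values, and the arithmetic of $O(1)$ matrix multiplications. The result extends to the $\ell_q$ norms with $2\le q\le p+\nu$.

The main ingredient is a method with a global, dimension-free linear rate on a class of functions that contains all convex polynomials of bounded degree. We also prove that the function values cannot be dropped. Without them, no randomized second-order method converges faster than $k^{-5}$ in high dimension, even on convex quartic polynomials.

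## 1. Introduction

We study the problem
$$\min_{x\in\mathbb R^d}f(x),\tag{1.1}$$
where $f$ is convex and has a minimizer $x^*$ within distance $R$ of a given point $x_0$. A point $x$ is $\epsilon$-accurate if $f(x)-f(x^*)\le\epsilon$. When $\nabla f$ is Lipschitz, gradient descent finds such a point in $O(\epsilon^{-1})$ iterations, and Nesterov's accelerated method [1] needs $O(\epsilon^{-1/2})$. An accelerated iteration costs no more than a plain one. We ask whether the gains from *high-order* smoothness can likewise be obtained without making iterations more expensive.

### 1.1. High-order Acceleration Methods and the Cost of an Iteration

Suppose that $\nabla^pf$ is $\nu$-Hölder continuous with constant $L$. Write
$$s:=p+\nu,\qquad Q:=LR^s/\epsilon .$$
Building on [2, 3, 4], Song, Jiang and Ma [5] gave a unified acceleration framework (UAF) that needs
$$O\Big(Q^{\frac{q}{(q+1)s-q}}\Big)\tag{1.2}$$
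iterations, where $q\in[2,s]$ is the order of uniform convexity of the proxy function. In the Euclidean norm one takes $q=2$ and obtains $O(Q^{2/(3s-2)})$.

The number of iterations is now well understood. Matching or nearly matching lower bounds hold for deterministic methods [6, 7], for randomized methods [8], and in $\ell_q$ norms [9]. The binary search inside each Euclidean iteration has been removed [10, 11].

The cost of an iteration is less well understood. A tensor step minimizes a regularized Taylor polynomial of degree $p$, and [5] leaves its efficient solution open for general $p$. Nesterov [12] showed that the Euclidean step for $p=3$ costs about as much as a Newton step. In that case third derivatives can be avoided altogether, which gives second-order methods with $\tilde O(Q^{1/5})$ iterations [13, 14, 15].

For $p\ge4$, the methods of Ahookhosh and Nesterov [16] use derivatives of order $2\lfloor p/2\rfloor$. Ahmadi, Chaudhry and Zhang [17] use derivatives of order $p$ and semidefinite programming. Lazy Hessian methods [18, 19] reduce the number of Hessians, but they exploit only second-order smoothness. To our knowledge, $\epsilon^{-1/5}$ is the best dimension-free complexity known with iterations of Newton cost, however large $p$ is.

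### 1.2. Acceleration at the Cost of Newton's Method and Our Results

We measure cost in *Newton units*. One unit consists of

- one evaluation of $(f,\nabla f,\nabla^2f)$,
- $d$ further evaluations of $f$, and
- $O(d^\omega)$ arithmetic operations, the cost of multiplying two $d\times d$ matrices.

Thus a unit is a dense Newton step together with as many function values as one finite-difference gradient requires.

Our main result, Theorem 4.4, holds for every $p\ge2$, every $\nu\in[0,1]$, and every $\ell_q$ norm with $2\le q\le s$. It states that, with high probability, an $\epsilon$-accurate point is found in
$$\tilde O\Big(Q^{\frac{q}{(q+1)s-q}}\Big)\quad\text{Newton units}.\tag{1.3}$$
Here $\tilde O$ hides constants depending on $p$ and logarithmic factors. For $q=2$ these factors do not depend on $d$. Table 1 compares (1.3) with earlier results.

**Table 1.** Euclidean methods for functions with Lipschitz $p$-th derivative. Logarithmic factors are omitted.

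| Method | Order $p$ | Information per iteration | Iterations |
|---|---|---|---|
| [3] | $2$ | order $2$ | $Q^{2/7}$ |
| [14, 15] | $3$ | order $2$ | $Q^{1/5}$ |
| [4, 5, 10, 11] | any | order $p$ | $Q^{2/(3p+1)}$ |
| [16] | any | order $2\lfloor p/2\rfloor$ | $Q^{2/(3p+1)}$ |
| Theorem 4.4 | any | order $2$, and $d$ values | $Q^{2/(3p+1)}$ |

The information we use does not depend on $p$, so one algorithm can attain the Euclidean rates for all $p$ at once (Corollary 4.5). If $f$ has Lipschitz derivatives of every order, its cost grows more slowly than every power of $1/\epsilon$.

### 1.3. Convex Polynomials and Our Results

The obstacle for $p\ge4$ already appears when $L=0$, that is, for convex polynomials. Their Hessians can vanish, so they need not be self-concordant. They can be minimized in polynomial time [20], and cutting-plane methods use $\tilde O(d)$ gradients and $\tilde O(d^3)$ further operations [21]. Faster methods are known for structured quartics [22, 23] and for $\ell_p$ regression [24, 25], with iteration counts that are powers of the dimension.

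We show that every convex polynomial of fixed degree can be minimized in
$$O\Big(\log\frac B\epsilon\,\log\log\frac B\epsilon\Big)\quad\text{Newton units},\tag{1.4}$$
where $B$ bounds its variation on the initial ball (Corollary 3.7). For a polynomial given by an arithmetic circuit of size $W$, this amounts to $\tilde O(dW+d^\omega)$ operations, compared with $\tilde O(dW+d^3)$ for cutting planes.

The function values are essential to (1.4). Theorem 5.1 shows that a randomized method making at most $\sqrt d/\log^2d$ value queries needs $\Omega(\epsilon^{-1/5})$ second-order queries on convex quartics in high dimension. Hence, in the usual oracle model, extra smoothness cannot improve the exponent of [14, 15].

### 1.4. Our Approach

The Hessian of a convex polynomial need not give an upper model of the function, so a Newton step can fail. It does give a lower model, up to a constant factor. We combine a few Hessians into a metric that remains a lower model in every direction and is also an upper model in a *random* direction. Then $O(d)$ steps along random directions halve the error.

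To build the metric, we maintain a Gaussian distribution around the current point. While its samples have large function values, we evaluate the Hessian at a sample and add it to the inverse covariance. A single Hessian may be far from the average Hessian. We show that it nevertheless removes a constant fraction of the excess value.

Several ingredients have precedents. Random search in a Hessian metric appears in [26, 27], and our search step is the three-point step of [28]. Our metric plays the role that Lewis weights [29] play in [23, 25]. Lemma 2.6 is a form of the engulfing property from Monge–Ampère theory [30]. The outer loop is a variant of high-order proximal acceleration [3, 14], related to the level and deep-cut schemes of [31, 32, 33]. We claim no novelty for its number of proximal steps.

## 2. Preliminaries

Throughout, $\|\cdot\|$ denotes $\|\cdot\|_q$. The symbol $\|\cdot\|_*$ denotes the dual norm, and also the induced norm of a multilinear form. For a convex $C^2$ function $F$, define the second difference
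$$\delta_F(x;h):=F(x+h)+F(x-h)-2F(x)=\int_{-1}^1(1-|t|)\,\nabla^2F(x+th)[h]^2\,dt.\tag{2.1}$$
As a function of $h$, it is even, convex, and zero at the origin. We drop the subscript when $F$ is clear.

**Definition 2.1 (Hölder Continuous Derivative).** Let $p\ge2$ and $\nu\in[0,1]$. A function $f\in C^p$ has $(p,\nu,L)$-Hölder continuous derivatives if
$$\|\nabla^pf(x)-\nabla^pf(y)\|_*\le(p-1)!\,L\|x-y\|^\nu\quad\text{for all }x,y .$$

**Definition 2.2 (Newton Unit).** Fix $\omega\in(2,3]$ such that $d\times d$ matrices can be multiplied in $O(d^\omega)$ operations. An algorithm costs $O(N)$ Newton units if it makes $O(N)$ queries to $(f,\nabla f,\nabla^2f)$, makes $O(dN)$ queries to $f$, and performs $O(d^\omega N)$ operations. Real arithmetic, real powers, and sampling a uniform or Gaussian scalar count as single operations.

The next definition isolates the property of polynomials that we need.

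**Definition 2.3 (Regular Function).** Let $m\ge2$ and $K\ge1$. A convex $C^2$ function $F$ is $(m,K)$-regular if
$$\nabla^2F(x+th)[h]^2\le K\max\{1,|t|\}^{m-2}\,\delta_F(x;h)\quad\text{for all }x,h\in\mathbb R^d,\ t\in\mathbb R.\tag{2.2}$$

Regularity is preserved by sums, positive multiples and affine substitutions, and by increasing $m$ or $K$.

**Example 2.4 (Regular Functions).**

(a) A convex polynomial of degree at most $m$ is $(m,K)$-regular, where $K$ depends only on $m$.

(b) For $2\le q\le s$, the function $\rho(x):=\frac1s\|x\|^s$ is $(s,(s-1)10^{s-1})$-regular, and $\delta_\rho(x;h)\ge10^{1-s}\|h\|^s$.

*Proof.* See Section A.1.

High-order smoothness enters our analysis only through the following lemma.

**Lemma 2.5.** Let $f$ be convex with $(p,\nu,L)$-Hölder continuous derivatives, and let $2\le q\le s=p+\nu$. Then for every $\hat x$, the function $f+L\rho(\cdot-\hat x)$ is $(s,K)$-regular, where $K$ depends only on $p$.

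*Proof.* See Section A.2.

Convexity extends the one-dimensional condition (2.2) to comparisons between different base points.

**Lemma 2.6.** Let $F$ be $(m,K)$-regular with minimum value $F^*$, and put $e(x):=F(x)-F^*$. Let $C_0:=3^mK+2$ and $C_1:=KC_0(K+2)$. Then for all $x,y,h,t$,
$$\delta(x;th)\le K\max\{t^2,|t|^m\}\,\delta(x;h),\tag{2.3}$$
$$\delta(x;y-x)\le C_0\big(e(x)+e(y)\big),\tag{2.4}$$
$$\delta(y;h)\le C_0\big(\delta(x;h)+e(x)+e(y)\big).\tag{2.5}$$
Moreover, if $e(x),e(y)\le\Lambda$ and $\delta(x;h)\le\theta\Lambda$ for some $\theta\in(0,1]$, then
$$\nabla^2F(y)[h]^2\le C_1\theta^{2/m}\Lambda.\tag{2.6}$$

*Proof.* See Section A.3.

Finally, we recall two standard facts.

- *Paley–Zygmund inequality.* A nonnegative random variable $Z$ with $0<\mathbb EZ^2<\infty$ satisfies $\Pr(Z\ge\frac12\mathbb EZ)\ge(\mathbb EZ)^2/(4\mathbb EZ^2)$.
- *Fernique's theorem* [34, Section 3.1]. If $\xi$ is a centered Gaussian vector and $N$ is a seminorm with $\Pr(N(\xi)\le1)\ge\frac34$, then $\mathbb EN(\xi)^k$ is bounded by a constant depending only on $k$.

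## 3. A Gaussian Newton Search for Regular Functions

In this section, $x^*$ denotes a minimizer of $F$, and $e=F-F^*$. All constants depend only on $(m,K)$.

**Assumption 3.1.** The function $F$ is $(m,K)$-regular. The set $\{F\le F(x_0)\}$ lies in the Euclidean ball of radius $D$ around $x_0$, and $e\le B$ on this ball. Also $0<\epsilon\le B$ and $0<\beta\le\frac12$.

The method keeps a point $x$, a covariance matrix $\Sigma$, and a bound $\Delta$ on the error. We measure the size of the Gaussian by
$$\varphi(x,\Sigma):=\mathbb E\,\delta(x;\xi),\qquad\xi\sim N(0,\Sigma).$$
With $C_2:=6C_0$, we will show that each epoch starts with
$$e(x)\le\Delta,\qquad\varphi(x,\Sigma)\le C_2\Delta.\tag{3.1}$$
The constants $A,J,\eta$ in Algorithm 1 are fixed in Lemmas 3.2–3.5. The constants $C_4,C_5$ are fixed in the proof of Theorem 3.6.

> **Algorithm 1: Gaussian Newton Search (GNS)**
>
> **Input:** $F,x_0,D,B,\epsilon,\beta$ as in Assumption 3.1.
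>
> Set $x=x_0$, $\Sigma=(D^2/d)I$, $\Delta=C_4B$, $E=\lceil\log_2(\Delta/\epsilon)\rceil$ and $n=\lceil C_5\log(2E/\beta)\rceil$.
>
> Perform $E$ epochs, each consisting of the following steps.
>
> 1. **Shrink.** Repeat $J$ times:
>    - Draw $n$ independent points $y=x+\sqrt\tau\,\xi$, where $\tau$ is uniform on $[0,1]$ and $\xi\sim N(0,\Sigma)$ is independent of $\tau$.
>    - Discard the points with $F(y)>F(x)+A\Delta$.
>    - If any remain, choose among their Hessians the matrix $H$ with the largest $\operatorname{tr}(\Sigma H)$, and set $\Sigma\leftarrow\big(\Sigma^{-1}+\frac{4d}{\Delta}H\big)^{-1}$.
> 2. **Search.** Repeat $n\lceil2d/\eta^2\rceil$ times: draw $\xi\sim N(0,\Sigma)$, and replace $x$ by the best of the three points $x$ and $x\pm\eta\xi/\sqrt d$.
> 3. Set $\Delta\leftarrow\Delta/2$.
>
> **Return** $x$.

First, if the Gaussian is too large, then a random Hessian detects this.

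**Lemma 3.2.** There are constants $\pi_0>0$ and $A\ge C_2+2$ with the following property. If (3.1) holds and $\varphi(x,\Sigma)>\Delta$, then with probability at least $\pi_0$ the point $y=x+\sqrt\tau\xi$ satisfies
$$F(y)\le F(x)+A\Delta,\qquad\operatorname{tr}\big(\Sigma\nabla^2F(y)\big)\ge\Delta/2.\tag{3.2}$$

*Proof.* See Section B.1.

The next lemma is the key step. One such Hessian, whatever its rank, reduces $\varphi$ by a constant multiple of $\Delta$.

**Lemma 3.3.** There is a constant $c_0>0$ with the following property. If (3.1) and (3.2) hold, and $\Sigma_+^{-1}=\Sigma^{-1}+\frac{4d}\Delta\nabla^2F(y)$, then
$$\varphi(x,\Sigma_+)\le\varphi(x,\Sigma)-c_0\Delta .$$
Without (3.1) and (3.2), we still have $\varphi(x,\Sigma_+)\le\varphi(x,\Sigma)$.

*Proof.* See Section B.2.

We set $J:=\lceil C_2/c_0\rceil$. Next we check that the Gaussian never becomes too small.

**Lemma 3.4.** Suppose that $e(x)\le\Delta$ held at the start of the current epoch and of every earlier one. Then every $z$ with $F(z)\le F(x_0)$ and $e(z)\le\Delta$ satisfies
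$$\langle\Sigma^{-1}(z-x^*),z-x^*\rangle\le C_3d,$$
where $C_3\ge1$ is a constant.

*Proof.* See Section B.3.

With both bounds on the Gaussian, random search makes progress.

**Lemma 3.5.** Let $\eta:=(18KC_0\sqrt{C_3})^{-1}$. Assume the hypothesis of Lemma 3.4, and assume $\varphi(x,\Sigma)\le\Delta$ at the start of Step 2. Then at the end of Step 2 we have $\varphi(x,\Sigma)\le3C_0\Delta$. With probability at least $1-2^{-n}$, we also have $e(x)\le\Delta/2$.

*Proof.* See Section B.4.

**Theorem 3.6 (Linear Convergence of GNS).** Under Assumption 3.1, Algorithm 1 returns a point with $F(x)\le F(x_0)$. With probability at least $1-\beta$, this point satisfies $e(x)\le\epsilon$. The cost is
$$O\big(\ell\log(\ell/\beta)\big)\ \text{Newton units},\qquad\ell:=\log(4B/\epsilon).\tag{3.3}$$

*Proof.* See Section B.5.

The assumption on the sublevel set can be removed by regularization.

**Corollary 3.7.** Let $f$ be $(m,K)$-regular, for example a convex polynomial of degree at most $m$. Suppose that the Euclidean ball of radius $R$ around $x_0$ contains a minimizer, and that $f-f^*\le B$ on this ball. Then for $\epsilon\le B$, an $\epsilon$-accurate point can be found with probability at least $1-\beta$ at the cost (3.3).

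*Proof.* See Section B.6.

## 4. Accelerated Algorithm for Every Order

We return to problem (1.1), and $x^*$ again denotes a minimizer of $f$. Constants in this section depend only on $p$.

**Assumption 4.1.** The function $f$ is convex and has $(p,\nu,L)$-Hölder continuous derivatives with respect to $\|\cdot\|_q$, where $2\le q\le s=p+\nu$. The ball $X:=\{x:\|x-x_0\|\le R\}$ contains $x^*$, and $f-f^*\le B$ on $X$. Also $0<\epsilon\le LR^s\le B$ and $0<\beta\le\frac12$.

The inequalities $\epsilon\le LR^s\le B$ can always be arranged by enlarging $L$ and $B$. We write
$$a:=\frac q{(q+1)s-q},\qquad\kappa:=\frac{4d^{1/2-1/q}B}{\epsilon}.$$

Instead of a tensor step, the algorithm takes a proximal step on $f$ itself. By Lemma 2.5, GNS can compute this step. The resulting point either lowers the function value or yields a hyperplane that separates the auxiliary point $z$ from $x^*$ by a fixed margin.

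> **Algorithm 2: Accelerated Gaussian Newton Search**
>
> **Input:** the data of Assumption 4.1.
>
> Set $x=x_0$ and $\Delta=B$. While $\Delta>\epsilon$, perform the following epoch.
>
> 1. Set $T=\lceil(8LR^s/\Delta)^a\rceil$, $\sigma=RT^{-1/q}$, $\lambda=2^{2-q}(\sigma/2)^{q-1}$ and $\psi=\frac1q\|\cdot-x_0\|^q$.
> 2. Repeat $\lceil4^qT\rceil$ times:
>    - Set $z=\operatorname{argmin}_X\psi$ and $\hat x=x+(z-x)/T$.
>    - Apply GNS to $F=f+L\rho(\cdot-\hat x)$, starting from $\hat x$, with the parameters of Lemma 4.3. Let $y$ be its output and $g=\nabla f(y)$. If $g=0$, return $y$.
>    - If $f(y)\le f(x)-\Delta/(4T)$, set $x\leftarrow y$ (a *descent step*).
>    - Otherwise set $\psi\leftarrow\psi+\lambda\langle g/\|g\|_*,\cdot-z\rangle$ (a *cut*).
> 3. Set $\Delta\leftarrow\Delta/2$.
>
> **Return** $x$.

The outer loop needs only one property of $y$:
$$\langle g,\hat x-y\rangle\ge\frac\sigma T\|g\|_*-\frac\Delta{4T}.\tag{4.1}$$

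**Lemma 4.2.** Suppose that an epoch starts with $f(x)-f^*\le\Delta$, and that (4.1) holds throughout the epoch. Then the epoch either returns a minimizer or ends with $f(x)-f^*\le\Delta/2$.

*Proof.* See Section C.1.

**Lemma 4.3.** Let $\beta'\in(0,\frac12]$. The parameters of GNS can be fixed in advance so that each call in Algorithm 2 satisfies (4.1) with conditional probability at least $1-\beta'$. Each call then costs $O(\log\kappa\,\log(\kappa/\beta'))$ Newton units.

*Proof.* See Section C.2.

**Theorem 4.4 (Every Order at the Cost of Newton's Method).** Under Assumption 4.1, Algorithm 2 returns an $\epsilon$-accurate point with probability at least $1-\beta$. Its cost is
$$O\left(\left[\Big(\frac{LR^{p+\nu}}\epsilon\Big)^{\frac q{(q+1)(p+\nu)-q}}+\log\kappa\right]\log\kappa\,\log\frac\kappa\beta\right)\ \text{Newton units}.$$

*Proof.* The levels $\Delta$ halve and exceed $\epsilon$. Summing $\lceil4^qT\rceil$ over the epochs therefore gives a bound $M=O(Q^a+\log\kappa)$ on the number of calls to GNS. Since $Q\le\kappa$, we have $M=O(\kappa)$. Take $\beta'=\beta/M$ in Lemma 4.3. With probability at least $1-\beta$, every call satisfies (4.1). Induction with Lemma 4.2 completes the proof. ∎

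**Corollary 4.5 (One Method for All Orders).** Let $q=2$, and let $f$ be convex and $C^2$, with $x^*\in X$ and $f-f^*\le B$ on $X$. There is one algorithm, given only $x_0,R,B,\epsilon,\beta$, with the following property. For every $p\ge2$ such that $f$ has $(p,1,L_p)$-Hölder continuous derivatives, its best point is $\epsilon$-accurate with probability at least $1-\beta$ after
$$\tilde O\Big(1+(L_pR^{p+1}/\epsilon)^{2/(3p+1)}\Big)\ \text{Newton units}.$$

*Proof.* See Section C.3.

## 5. A Lower Bound for Methods with Few Function Values

A *second-order query* returns $(f,\nabla f,\nabla^2f)$ at a point, and a *value query* returns $f$.

For deterministic second-order methods, the quartic chain of [6, 12] already limits the rate to $k^{-5}$. A randomized method, however, can probe the whole chain with Hessians at random points. The randomized lower bounds of [8] prevent this by using functions that are locally constant in the hidden directions, which a polynomial cannot be. We instead hide the chain under a small random quartic. Masking by Gaussian noise was used for matrix queries in [35].

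**Theorem 5.1.** For every $T\ge1$ there is a $d_0$ such that the following holds for all $d\ge d_0$. Consider any randomized algorithm that makes at most $T$ second-order queries and at most $\sqrt d/\log^2d$ value queries. Then there is a convex quartic polynomial $f$ on $\mathbb R^d$ such that:

- the ball $\{\|x\|_2\le2\}$ contains a minimizer, and $f-f^*\le70$ on this ball;
- with probability at least $3/4$, the output $x$ of the algorithm satisfies $f(x)-f^*\ge\frac14(4T+4)^{-5}$.

*Proof.* See Section D.1.

On the same functions, Corollary 3.7 uses only $O(\log\frac1\epsilon\log\log\frac1\epsilon)$ Hessians and $d$ times as many values.

## 6. Implementation Details and Arithmetic Cost

### 6.1. The Cost of a Newton Unit

If $f$ is computed by a straight-line program of size $W$, automatic differentiation gives its Hessian in $O(dW)$ operations [36]. The $d$ function values have the same cost. A unit therefore takes $O(dW+d^\omega)$ operations, as a Newton step does.

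Now let $f(x)=\sum_{i=1}^N\phi_i((Gx)_i)$, where $G\in\mathbb R^{N\times d}$ and $N\ge d$. Assume that each $\phi_i$ and its first two derivatives take $O(1)$ operations. The directions in Step 2 of GNS do not depend on the progress of the search. We can therefore draw $d$ of them in advance and multiply them by $G$ in one product. Each function value then costs $O(N)$. A unit takes $O(Nd^{\omega-1})$ operations, which is again the cost of a Newton step.

### 6.2. Comparison with Cutting Planes

The cutting-plane method of [21] needs no smoothness and takes $\tilde O(dW+d^3)$ operations. When $W\le d^{\omega-1}$, Theorem 4.4 gives the smaller total for $Q^a\ll d^{3-\omega}$. Corollary 3.7 gives $\tilde O(d^\omega)$ in place of $\tilde O(d^3)$. This gain in arithmetic relies on $\omega<3$. Our bounds on the numbers of queries do not.

## 7. Conclusions

The rate of accelerated tensor methods of any order can be attained, up to logarithmic factors, with iterations that cost one Newton unit. Hessians supply a metric that is accurate in random directions, and function values make use of it. Theorem 5.1 shows that second-order queries alone cannot do the same.

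Our constants grow quickly with $p$, and we have not tested the method numerically. The analysis does not cover the nonsmooth composite terms of [5], or $\ell_q$ norms with $q<2$. The number of function values needed for (1.4) lies between roughly $\sqrt d$ and $d$. Finally, the lower bounds of [6–9] charge equally for every query, so they do not show that (1.3) is optimal when cost is counted in Newton units.

## Appendix A. Proofs for Section 2

### A.1. Proof of Example 2.4

(a) All norms on the space of univariate polynomials of degree at most $k$ are equivalent. So there is a constant $b_k$ such that every such polynomial $P$ satisfies
$$|P(t)|\le b_k\max\{1,|t|\}^k\int_{-1}^1(1-|\tau|)|P(\tau)|\,d\tau.\tag{A.1}$$
Apply this to $P(t)=\nabla^2F(x+th)[h]^2\ge0$ and use (2.1).

(b) The function $\rho$ is $C^2$. For $y\ne0$, with the convention $0^0=1$,
$$\nabla^2\rho(y)[h]^2=(q-1)\|y\|^{s-q}\sum_i|y_i|^{q-2}h_i^2+(s-q)\|y\|^{s-2q}\Big(\sum_i|y_i|^{q-2}y_ih_i\Big)^2.$$
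By Cauchy–Schwarz, this lies between $1$ and $s-1$ times $\|y\|^{s-q}\sum_i|y_i|^{q-2}h_i^2$. Define
$$\Psi:=(\|x\|+\|h\|)^{s-q}\sum_i(|x_i|+|h_i|)^{q-2}h_i^2\ \ge\ \|h\|^s .$$
Then $\nabla^2\rho(x+th)[h]^2\le(s-1)\max\{1,|t|\}^{s-2}\Psi$. It remains to prove $\delta_\rho(x;h)\ge10^{1-s}\Psi$.

For vectors $u,v$ in any normed space, call $t\in[-\frac12,\frac12]$ *bad* if $\|u+tv\|<(\|u\|+\|v\|)/10$. If a bad $t$ exists, the triangle inequality gives $\|u\|<\|v\|$. It then shows that any two bad points differ by at most $2/5$.

Fix $i$, and apply this to both $(x,h)$ and $(x_i,h_i)$. The points that are bad for neither pair have measure at least $1/5$, and $1-|t|\ge\frac12$ at these points. Integrating the $i$-th term over them and summing over $i$ gives $\delta_\rho(x;h)\ge\frac1{10}\cdot10^{2-s}\Psi$. ∎

### A.2. Proof of Lemma 2.5

Let $u(t)=\nabla^2f(x+th)[h]^2\ge0$, and let $P$ be its Taylor polynomial of degree $p-2$ at $0$. Definition 2.1 gives $|u(t)-P(t)|\le pL|t|^{s-2}\|h\|^s$. By (A.1) and (2.1),
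$$u(t)\le\max\{1,|t|\}^{s-2}\Big(b_{p-2}\,\delta_f(x;h)+(b_{p-2}+1)\,pL\|h\|^s\Big).$$
By Example 2.4(b), $\|h\|^s\le10^{s-1}\delta_\rho(x-\hat x;h)$. Adding inequality (2.2) for $L\rho(\cdot-\hat x)$ proves the lemma. ∎

### A.3. Proof of Lemma 2.6

We have
$$\delta(x;th)=\int_{-|t|}^{|t|}(|t|-|\tau|)\,\nabla^2F(x+\tau h)[h]^2\,d\tau,$$
so (2.2) gives (2.3).

Put $w=(x+y)/2$ and $v=(y-x)/2$. Both $\delta(w;v)$ and $2e(w)$ are at most $e(x)+e(y)$. Hence (2.3) gives
$$e(2y-x)+e(2x-y)=\delta(w;3v)+2e(w)\le(C_0-1)\big(e(x)+e(y)\big).\tag{A.2}$$
Since $\delta(x;y-x)\le e(y)+e(2x-y)$, we obtain (2.4).

The point $y\pm h$ is the midpoint of $2y-x$ and $x\pm2h$. Therefore
$$\delta(y;h)\le e(y+h)+e(y-h)\le e(2y-x)+\tfrac12\delta(x;2h)+e(x).$$
Now (A.2) and (2.3) give (2.5).

For (2.6), let $t=\theta^{-1/m}\ge1$. Then $\delta(x;th)\le K\Lambda$ by (2.3), and so $\delta(y;th)\le C_0(K+2)\Lambda$ by (2.5). Finally, (2.2) gives $t^2\nabla^2F(y)[h]^2\le K\delta(y;th)$. ∎

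## Appendix B. Proofs for Section 3

By (2.3) and (2.2), $F$ and its first two derivatives grow at most polynomially. This justifies the Gaussian expectations and the integration by parts below.

### B.1. Proof of Lemma 3.2

Let $Z=\operatorname{tr}(\Sigma\nabla^2F(y))\ge0$. Gaussian integration by parts gives
$$\frac{d}{d\tau}\mathbb E_\xi F(x+\sqrt\tau\xi)=\tfrac12\mathbb E_\xi\operatorname{tr}\big(\Sigma\nabla^2F(x+\sqrt\tau\xi)\big).$$
Integrating over $\tau\in[0,1]$ yields $\mathbb EZ=\varphi(x,\Sigma)>\Delta$.

We now bound $\mathbb EZ^2$. First,
$$e(y)\le\delta(x;\sqrt\tau\xi)+2e(x)\le\delta(x;\xi)+2\Delta.\tag{B.1}$$
Let $\xi'$ be an independent copy of $\xi$. By (2.2), (2.5), (3.1) and (B.1),
$$Z=\mathbb E_{\xi'}\nabla^2F(y)[\xi']^2\le KC_0\big((C_2+3)\Delta+\delta(x;\xi)\big).$$

The set $\{h:\delta(x;h)\le4C_2\Delta\}$ is a closed, symmetric, convex neighborhood of $0$. By Markov's inequality, it contains $\xi$ with probability at least $3/4$. Let $N$ be its gauge. By (2.3),
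$$\delta(x;\xi)\le4KC_2\Delta\max\{1,N(\xi)\}^m .$$
Fernique's theorem now gives $\mathbb EZ^2=O(\Delta^2)$. By Paley–Zygmund, $\Pr(Z\ge\Delta/2)\ge2\pi_0$ for a constant $\pi_0\in(0,\frac12]$.

Set $A=(C_2+2)/\pi_0$. By (B.1) and Markov's inequality, $\Pr(e(y)>A\Delta)\le\pi_0$. So (3.2) holds with probability at least $\pi_0$. ∎

### B.2. Proof of Lemma 3.3

Let $H=\nabla^2F(y)$. Since $\Sigma_+\preceq\Sigma$, we can write $\xi=\xi_++w$, where $\xi_+\sim N(0,\Sigma_+)$ and $w\sim N(0,\Sigma-\Sigma_+)$ are independent. By symmetry,
$$\varphi(x,\Sigma)-\varphi(x,\Sigma_+)=2\mathbb E\big[F(x+\xi_++w)-F(x+\xi_+)\big]=\mathbb E\,\delta(x+\xi_+;w)\ge0.\tag{B.2}$$
This proves the last assertion. Now assume (3.1) and (3.2).

From $\frac{4d}\Delta H\preceq\Sigma_+^{-1}$ we get $\operatorname{tr}(\Sigma_+H)\le\Delta/4$. Hence $\mathbb EH[w]^2\ge\Delta/4$. A positive semidefinite quadratic form of a centered Gaussian has second moment at most three times its squared mean. So Paley–Zygmund gives
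$$\Pr\big(H[w]^2\ge\Delta/8\big)\ge1/12.\tag{B.3}$$

Put $\Lambda=(A+1)\Delta$, so that $e(y)\le\Lambda$. We have
$$\mathbb Ee(x+\xi_+)=e(x)+\tfrac12\varphi(x,\Sigma_+)\le(1+C_2/2)\Delta\le\Lambda/2 .$$
Therefore
$$\Pr\big(e(x+\xi_+)\le\Lambda\big)\ge1/2.\tag{B.4}$$

Fix a constant $\theta\in(0,1]$ with $C_1\theta^{2/m}(A+1)<1/8$. The events in (B.3) and (B.4) are independent. When both occur, we must have $\delta(x+\xi_+;w)>\theta\Lambda$. Indeed, otherwise (2.6), applied to the points $x+\xi_+$ and $y$, would give $H[w]^2<\Delta/8$. By (B.2), the lemma holds with $c_0=\theta/24$. ∎

### B.3. Proof of Lemma 3.4

Let $\Delta_i$ be the level of epoch $i$, let $j$ be the current epoch, and put $h=z-x^*$. By (2.4), for every $i\le j$,
$$\delta(x^*;h)\le C_0\Delta_j\le2^{-(j-i)}(A+1)\Delta_i .$$
A Hessian $H$ used in epoch $i$ was evaluated at a point $y$ with $e(y)\le(A+1)\Delta_i$. Thus (2.6) gives
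$$H[h]^2\le C_1\,2^{-2(j-i)/m}(A+1)\Delta_i .$$
Each epoch adds at most $J$ Hessians to $\Sigma^{-1}$, and $\|h\|_2\le2D$. Summing over the epochs,
$$\langle\Sigma^{-1}h,h\rangle\le4d+\frac{4dJC_1(A+1)}{1-2^{-2/m}}=:C_3d.\qquad∎$$

### B.4. Proof of Lemma 3.5

The search never increases $F$. So by (2.5), every iterate $z$ of Step 2 satisfies $\varphi(z,\Sigma)\le3C_0\Delta$.

For any $h$, the two quantities $F(z\pm h)-F(z)\mp\langle\nabla F(z),h\rangle$ are nonnegative and sum to $\delta(z;h)$. With (2.3), this shows that the next iterate $z_+$ satisfies
$$F(z)-F(z_+)\ge\frac\eta{\sqrt d}\,|\langle\nabla F(z),\xi\rangle|-\frac{K\eta^2}d\,\delta(z;\xi).$$

Suppose $e(z)>\Delta/2$. Convexity gives $\langle\nabla F(z),z-x^*\rangle>\Delta/2$. By Lemma 3.4 and Cauchy–Schwarz, the Gaussian variable $\langle\nabla F(z),\xi\rangle$ has standard deviation at least $\Delta/(2\sqrt{C_3d})$. Since $\sqrt{2/\pi}\ge2/3$,
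$$\mathbb E\big[F(z)-F(z_+)\mid z\big]\ge\frac\Delta d\Big(\frac\eta{3\sqrt{C_3}}-3KC_0\eta^2\Big)=\frac{3KC_0\eta^2\Delta}d\ge\frac{\eta^2\Delta}d .$$

Consider a block of $\lceil2d/\eta^2\rceil$ steps, and condition on its starting point. Let $\pi'$ be the probability that $e>\Delta/2$ at the end of the block. Then $e>\Delta/2$ with probability at least $\pi'$ at each step, so the expected total decrease is at least $2\Delta\pi'$. The total decrease is at most $\Delta$, and hence $\pi'\le\frac12$. Step 2 consists of $n$ such blocks. ∎

### B.5. Proof of Theorem 3.6

For $\|h\|_2\le D$ we have $\delta(x_0;h)\le2B$. By (2.3), the initial Gaussian satisfies
$$\varphi(x_0,\Sigma)\le2KB\,\mathbb E\max\{1,\|\xi\|_2/D\}^m\le C_4B$$
for a constant $C_4\ge2$. Thus (3.1) holds in the first epoch.

Suppose that (3.1) has held at the start of every epoch so far. Consider a repetition of Step 1 that begins with $\varphi(x,\Sigma)>\Delta$. By Lemma 3.2, the chosen point satisfies (3.2), except with probability at most $(1-\pi_0)^n$. In that case Lemma 3.3 reduces $\varphi$ by at least $c_0\Delta$. No repetition increases $\varphi$. So, unless one of these exceptions occurs, Step 1 ends with $\varphi(x,\Sigma)\le\Delta$.

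Since $3C_0\Delta=C_2\Delta/2$, Lemma 3.5 then gives (3.1) for the next epoch, except with probability $2^{-n}$. The total failure probability is at most $E\big(J(1-\pi_0)^n+2^{-n}\big)$. This is at most $\beta$ for a large enough constant $C_5$. On success, the final error is at most $2^{-E}C_4B\le\epsilon$.

An epoch uses at most $Jn$ Hessians and $O(nd)$ function values. It performs $O(1)$ inversions and Cholesky factorizations, each in $O(d^\omega)$ operations [37]. Gaussian vectors are generated $d$ at a time by one matrix product, and each trace takes $O(d^2)$ operations. An epoch therefore costs $O(n)$ units, and $E=O(\ell)$. ∎

### B.6. Proof of Corollary 3.7

Let $F=f+\epsilon\|\cdot-x_0\|_2^2/(2R^2)$. This function is $(m,K)$-regular, and $f^*\le F^*\le f^*+\epsilon/2$. The set $\{F\le F(x_0)\}$ lies within distance $D=R\sqrt{2B/\epsilon}$ of $x_0$. On that ball, (2.3) gives
$$F(x)-F^*\le\delta_f(x_0;x-x_0)+3B\le5KB(D/R)^m .$$
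Apply Theorem 3.6 with this bound and accuracy $\epsilon/2$. ∎

## Appendix C. Proofs for Section 4

### C.1. Proof of Lemma 4.2

Suppose that the epoch is completed and ends with $f(x)-f^*>\Delta/2$. Since $f(x)$ never increases, this inequality holds throughout the epoch. In particular, there are fewer than $2T$ descent steps.

Consider a cut, and let $w=x+(x^*-x)/T$. By convexity,
$$f(w)<f(x)-\frac\Delta{2T}<f(y)-\frac\Delta{4T},$$
so $\langle g,y-w\rangle>\Delta/(4T)$. Add (4.1) and use $\hat x-w=(z-x^*)/T$. This gives
$$\langle g,z-x^*\rangle>\sigma\|g\|_* .$$
Hence each cut lowers $\psi(x^*)$ by at least $\lambda\sigma$.

The scalar function $|t|^q/q$ is uniformly convex of order $q$ with constant $2^{2-q}$ [2]. Summing over coordinates and using the optimality of $z$, we get
$$\psi(z')\ge\psi(z)+\frac{2^{2-q}}q\|z'-z\|^q\quad\text{for all }z'\in X .$$
So each cut lowers $\min_X\psi$ by at most
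$$\max_{t\ge0}\Big(\lambda t-\frac{2^{2-q}}qt^q\Big)\le\frac{\lambda\sigma}2 .$$

The nonnegative quantity $\psi(x^*)-\min_X\psi$ starts at no more than $R^q/q$. Each cut reduces it by at least $\lambda\sigma/2=4^{1-q}R^q/T$. Hence there are at most $4^qT/8$ cuts. But $2T+4^qT/8<4^qT$, which is a contradiction. ∎

### C.2. Proof of Lemma 4.3

Define
$$\bar T=\lceil(8Q)^a\rceil,\qquad R_1=(sB/L)^{1/s}\ge R,\qquad D=d^{1/2-1/q}R_1 .$$
Every epoch has $T\le\bar T$. Let $K$ be the constant of Lemma 2.5.

*Step 1: the points stay bounded.* We always have $z\in X$ and $f(x)\le f(x_0)$, so $f(\hat x)-f^*\le B$. Consequently, $F(y')\le F(\hat x)$ implies $\|y'-\hat x\|\le R_1$, and hence $\|y'-\hat x\|_2\le D$. This applies to every output $y$ of GNS.

If $\|x-x_0\|\le R+R_1\bar T$, then
$$\|\hat x-x_0\|\le R+(1-1/T)R_1\bar T,\qquad\|y-x_0\|\le R+R_1\bar T .$$
By induction, these bounds hold throughout the algorithm.

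*Step 2: the values stay bounded.* Let $F_0=f+L\rho(\cdot-x_0)$. For $\|h\|\le R$ we have $\delta_{F_0}(x_0;h)\le3B$. So for $t\ge1$, (2.3) gives
$$f(x_0+th)-f^*\le\delta_{F_0}(x_0;th)+2B\le(3K+2)Bt^s .$$
Every point within $\ell_q$ distance $2D$ of $\hat x$ lies within $4D\bar T$ of $x_0$. Since $F^*\ge f^*$, all such points satisfy
$$F-F^*\le\bar B:=(3K+3)\,B\,(4D\bar T/R)^s .$$
Thus Assumption 3.1 holds for $F$ with starting point $\hat x$, radius $D$ and bound $\bar B$.

We run GNS with failure probability $\beta'$ and accuracy
$$\zeta=\mu^2\bar B,\qquad\text{where }\mu=\frac\epsilon{48K\bar T\bar B}.$$
The quantities $\bar T$, $D/R$ and $\bar B/\epsilon$ are bounded by a polynomial in $\kappa$, so $\log(4\bar B/\zeta)=O(\log\kappa)$. The derivatives of $\rho$ and the point $z$ have closed forms. Theorem 3.6 therefore gives the stated cost.

*Step 3: a successful call satisfies (4.1).* Suppose $F(y)-F^*\le\zeta$. For $\|h\|\le R_1$ we have $\delta_F(y;h)\le2\bar B$. By convexity and (2.3),
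$$\mu\langle\nabla F(y),h\rangle\le F(y+\mu h)-F(y)\le\zeta+\delta_F(y;\mu h)\le3K\mu^2\bar B .$$
Hence $R_1\|\nabla F(y)\|_*\le\epsilon/(16\bar T)\le\Delta/(16T)$.

Let $t=\|y-\hat x\|\le R_1$ and $r=\sigma/T\le R_1$. We have $g=\nabla F(y)-L\nabla\rho(y-\hat x)$. The gradient of $\rho$ satisfies $\|\nabla\rho(h)\|_*=\|h\|^{s-1}$ and $\langle\nabla\rho(h),h\rangle=\|h\|^s$. Therefore
$$r\|g\|_*-\langle g,\hat x-y\rangle\le Lt^{s-1}(r-t)+2R_1\|\nabla F(y)\|_*\le Lr^s+\frac\Delta{8T}.$$
Finally, $1/a=s-1+s/q$, so the choice of $T$ gives $Lr^s=LR^sT^{-1-1/a}\le\Delta/(8T)$. This proves (4.1). ∎

### C.3. Proof of Corollary 4.5

For integers $p\ge2$ and $i\ge0$, consider Algorithm 2 with $\nu=1$, $L=2^i\epsilon/R^{p+1}$, and $B$ replaced by $\max\{B,2^i\epsilon\}$. Each such run is well defined, whether or not its smoothness assumption is true.

In round $k=1,2,\dots$, start every run with $p^2(i+1)^2\le2^k$ afresh, and stop it after $\lfloor2^k/(p^2(i+1)^2)\rfloor$ units. Keep the best point found so far. Round $k$ costs $O(2^k)$ units.

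Given $p$, let $i\ge0$ be the least integer with $2^i\epsilon\ge L_pR^{p+1}$. Theorem 4.4 applies to run $(p,i)$. This run is completed after a total cost of $O(p^2(i+1)^2)$ times its own. ∎

## Appendix D. Proofs for Section 5

### D.1. Proof of Theorem 5.1

All norms of vectors are Euclidean here, and asymptotic notation refers to $d\to\infty$ with $T$ fixed.

*The instance.* Put
$$N=T+1,\quad n=4N,\quad\eta=n^{-3/2},\quad\lambda=\tfrac14n^{-5},\quad\varsigma=\frac1{\sqrt d\log d}.$$
Let $v_1,\dots,v_n\sim N(0,I/d)$ be independent, and let $v_{n+1}=0$. Define $a_i=v_i-v_{i+1}$ and $S_j=\frac14\sum_{i\le j}a_i^{\otimes4}$. Let $Y$ be an independent standard Gaussian in the space of symmetric 4-tensors with the Frobenius inner product. Set
$$f(x)=(S_n+\varsigma Y)[x]^4+\lambda\|x\|^4-\eta^3\langle v_1,x\rangle .$$

A standard net argument shows that the operator norm of $Y$ is $O(\sqrt d)$ with probability $1-o(1)$. So with probability $1-o(1)$, the operator norm of $\varsigma Y$ is $o(1)$ and the Gram matrix of $v_1,\dots,v_n$ is $I+o(1)$. On this event $f$ is convex, because the Hessian of $\lambda\|x\|^4$ is at least $4\lambda\|x\|^2I$.

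For every real $b$ we have $\frac14b^4-\eta^3b\ge-\frac34\eta^4$. Apply this to $b=\langle a_i,x\rangle$ and sum over $i\le j$. For each $j\le n$, we obtain
$$f(x)\ge-\tfrac34j\eta^4-\eta^3\langle v_{j+1},x\rangle+\tfrac\lambda2\|x\|^4.\tag{D.1}$$

Note that $n\eta^4=n^{-5}$. The point $\eta\sum_i(n+1-i)v_i$ has norm at most $1+o(1)$, and evaluating $f$ there gives
$$f^*\le-\tfrac12n^{-5}+o(1).$$
Taking $j=n$ in (D.1) shows that $\|x^*\|^4\le6$ and $f^*\ge-1$. For $\|x\|\le2$ we have $S_n[x]^4\le\frac14\big(\sum_i\langle a_i,x\rangle^2\big)^2\le64+o(1)$. Hence $f-f^*\le70$ on that ball.

Taking $j=N$ in (D.1), every $x$ with $|\langle v_{N+1},x\rangle|\le d^{-1/8}\|x\|$ satisfies
$$f(x)-f^*\ge\tfrac12n^{-5}-\tfrac3{16}n^{-5}-o(1)\ge\tfrac14n^{-5}.\tag{D.2}$$
It remains to show that the output is such a point with probability $1-o(1)$.

*A stronger oracle.* We may assume that the algorithm makes exactly $T$ second-order queries. Treat its output as the $N$-th such query, and give it $v_1$ for free. Stage $j$ consists of the value queries that follow the $(j-1)$-th second-order query, together with the $j$-th second-order query.

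Let $U$ be the span of all queries made so far, and let $U_j$ be this span at the end of stage $j$, with $U_0=\{0\}$. Then $\dim U_j\le k:=N+\sqrt d/\log^2d$. Let $\mathcal E(U)$ be the span of the symmetrizations of $u\otimes u'\otimes w\otimes w'$, where $u,u'\in U$ and $w,w'\in\mathbb R^d$.

After a value query in stage $j$, we reveal the projection of $S_n+\varsigma Y$ onto $\mathcal E(U_{j-1})+\operatorname{Sym}^4U$. At the end of stage $j$, we reveal its projection onto $\mathcal E(U_j)$. These projections determine the true answers.

The revealed subspaces are nested. So each query reveals one new component $\Pi(S_n+\varsigma Y)$, where $\Pi$ projects onto the orthogonal increment. Given the $v_i$ and the past, this component has law $N(\Pi S_n,\varsigma^2\Pi)$. In an orthonormal basis obtained from the queries by Gram–Schmidt, all these subspaces are spanned by symmetrized monomials. In particular, the increment of a value query lies in $\operatorname{Sym}^4U$.

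*An ideal process.* Define a second process in which the new components in stage $j$ are $\Pi(S_j+\varsigma Y)$. Before the last answer of stage $j$, its transcript depends on $v_{j+1},\dots,v_n$ only through the inner products of $v_{j+1}$ with the queries.

Fix $i\ge j+1$. Reveal the inner products of $v_i$ with the Gram–Schmidt vectors one at a time. Each is a fresh $N(0,1/d)$ variable. Hence, in the ideal process,
$$d\,\|\Pi_{U_j}v_i\|^2\ \text{ is stochastically dominated by }\ \chi^2_{\lceil k\rceil}.\tag{D.3}$$

Splitting a vector $b$ into its components in $U$ and $U^\perp$ gives
$$\|\Pi_{\mathcal E(U)}b^{\otimes4}\|_F^2=\sum_{l=2}^4\binom4l\|\Pi_Ub\|^{2l}\|\Pi_{U^\perp}b\|^{8-2l}\le6\,\|\Pi_Ub\|^4\|b\|^4.\tag{D.4}$$

The tensor $S_n-S_j$ involves only the $v_i$ with $i\ge j+1$. The increments in stage $j$ are mutually orthogonal subspaces of $\mathcal E(U_j)$. Apply the chain rule for relative entropy to the joint law of the $v_i$, the algorithm's randomness, and the transcript. With (D.3), (D.4) and Cauchy–Schwarz, it gives
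$$\mathrm{KL}(\text{ideal}\,\|\,\text{real})\le\frac1{2\varsigma^2}\sum_{j=1}^N\mathbb E_{\rm ideal}\big\|\Pi_{\mathcal E(U_j)}(S_n-S_j)\big\|_F^2=O\Big(\frac{k^2}{\varsigma^2d^2}\Big)=O\Big(\frac1{\log^2d}\Big).$$
By Pinsker's inequality, the two laws are within $o(1)$ in total variation.

In the ideal process, (D.3) and Markov's inequality give $\|\Pi_{U_N}v_{N+1}\|\le d^{-1/8}$ with probability $1-o(1)$. The same therefore holds in the real process. The output lies in $U_N$, so (D.2) applies to it.

Thus, with probability $1-o(1)$, the function $f$ has the stated properties and the algorithm fails on it. Averaging over $f$ yields one fixed function on which the algorithm fails with probability at least $3/4$. ∎

## References

[1] Yu. Nesterov. A method of solving a convex programming problem with convergence rate $O(1/k^2)$. *Soviet Math. Dokl.*, 1983.

[2] Yu. Nesterov. Accelerating the cubic regularization of Newton's method on convex problems. *Math. Program.*, 2008.

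[3] R. Monteiro and B. Svaiter. An accelerated hybrid proximal extragradient method for convex optimization and its implications to second-order methods. *SIAM J. Optim.*, 2013.

[4] A. Gasnikov et al. Near optimal methods for minimizing convex functions with Lipschitz $p$-th derivatives. *COLT*, 2019.

[5] C. Song, Y. Jiang and Y. Ma. Unified acceleration of high-order algorithms under Hölder continuity and uniform convexity. arXiv:1906.00582.

[6] Y. Arjevani, O. Shamir and R. Shiff. Oracle complexity of second-order methods for smooth convex optimization. *Math. Program.*, 2019.

[7] G. Grapiglia and Yu. Nesterov. Tensor methods for minimizing convex functions with Hölder continuous higher-order derivatives. *SIAM J. Optim.*, 2020.

[8] A. Garg, R. Kothari, P. Netrapalli and S. Sherif. Near-optimal lower bounds for convex optimization for all orders of smoothness. *NeurIPS*, 2021.

[9] J. P. Contreras, C. Guzmán and D. Martínez-Rubio. Non-Euclidean high-order smooth convex optimization. *COLT*, 2025.

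[10] D. Kovalev and A. Gasnikov. The first optimal acceleration of high-order methods in smooth convex optimization. *NeurIPS*, 2022.

[11] Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin and A. Sidford. Optimal and adaptive Monteiro–Svaiter acceleration. *NeurIPS*, 2022.

[12] Yu. Nesterov. Implementable tensor methods in unconstrained convex optimization. *Math. Program.*, 2021.

[13] Yu. Nesterov. Superfast second-order methods for unconstrained convex optimization. *J. Optim. Theory Appl.*, 2021.

[14] Yu. Nesterov. Inexact high-order proximal-point methods with auxiliary search procedure. *SIAM J. Optim.*, 2021.

[15] D. Kamzolov and A. Gasnikov. Near-optimal hyperfast second-order method for convex optimization and its sliding. Preprint, 2020.

[16] M. Ahookhosh and Yu. Nesterov. High-order methods beyond the classical complexity bounds, I and II. Preprints, 2021.

[17] A. A. Ahmadi, A. Chaudhry and J. Zhang. Higher-order Newton methods with polynomial work per iteration. *Adv. Math.*, 2024.

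[18] N. Doikov, E. M. Chayti and M. Jaggi. Second-order optimization with lazy Hessians. *ICML*, 2023.

[19] X. Zhang, L. Chen, C. Liu and J. Zhang. Near-optimal convex optimization with lazy second-order oracles. arXiv:2610.03222.

[20] L. Slot, D. Steurer and M. Wiedmer. Hesse's redemption: efficient convex polynomial programming. Preprint, 2025.

[21] H. Jiang, Y. T. Lee, Z. Song and S. C. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. *STOC*, 2020.

[22] B. Bullins. Fast minimization of structured convex quartics. Preprint, 2018.

[23] R.-A. Dragomir and Yu. Nesterov. Convex quartic problems: homogenized gradient method and preconditioning. Preprint, 2023.

[24] D. Adil, R. Kyng, R. Peng and S. Sachdeva. Iterative refinement for $\ell_p$-norm regression. *SODA*, 2019.

[25] A. Jambulapati, Y. P. Liu and A. Sidford. Improved iteration complexities for overconstrained $p$-norm regression. *STOC*, 2022.

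[26] D. Leventhal and A. Lewis. Randomized Hessian estimation and directional search. *Optimization*, 2011.

[27] S. Stich, C. Müller and B. Gärtner. Variable metric random pursuit. *Math. Program.*, 2016.

[28] E. Bergou, E. Gorbunov and P. Richtárik. Stochastic three points method for unconstrained smooth minimization. *SIAM J. Optim.*, 2020.

[29] M. B. Cohen and R. Peng. $\ell_p$ row sampling by Lewis weights. *STOC*, 2015.

[30] C. Gutiérrez and Q. Huang. Geometric properties of the sections of solutions to the Monge–Ampère equation. *Trans. Amer. Math. Soc.*, 2000.

[31] G. Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. *Math. Program.*, 2015.

[32] D. Martínez-Rubio, B. Bullins, C. Guzmán and M. Molina. Near-optimal acceleration for smooth $\ell_p/\ell_q$ nondual convex first-order oracle optimization. arXiv:2609.21880.

[33] T. Loginov et al. The complexity of convex optimization with mismatched geometry. arXiv:2609.32910.

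[34] M. Ledoux and M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.

[35] M. Simchowitz, A. El Alaoui and B. Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. *STOC*, 2018.

[36] A. Griewank and A. Walther. *Evaluating Derivatives*. SIAM, 2008.

[37] J. Bunch and J. Hopcroft. Triangular factorization and inversion by fast matrix multiplication. *Math. Comp.*, 1974.
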